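\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheoremstyle{mythm}{}{}{\itshape}{}{\bfseries}{}{.5em}{#1 #2 \thmnote{(#3)}}
\theoremstyle{mythm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fi}{\mathcal{F}}
\newcommand{\Gi}{\mathcal{G}}
\newcommand{\Ti}{\mathcal{T}}
\newcommand{\Ui}{\mathcal{U}}
\newcommand{\zero}{\underline{0}}
\newcommand{\psib}{\boldsymbol{\psi}}
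\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Asto}[1]{\underset{{#1}\to\infty}{\Longrightarrow}}

\begin{document}

\title{Complete convergence for the double contact process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The \emph{double contact process} (2CP) couples a \emph{contact process} (CP) on $\Z^d$ with a \emph{cancellative contact process} (cCP), also called the annihilating branching process. Latz and Swart found its long-time limit for shift-invariant initial laws. We find the limit for every initial law, in every dimension and for all parameter values. It is a mixture of four invariant laws, weighted according to which components survive. In particular, the cCP satisfies the complete convergence theorem for all parameter values. The main step is to show that survival of the cCP implies a finite-size condition of Bezuidenhout--Grimmett type, although neither monotonicity nor the FKG inequality is available. The same condition shows that the survival probability of the cCP is continuous in the parameters, so that the cCP dies out at its critical points.
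\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Aim of the paper}

Latz and Swart \cite{LS23} used a monoid duality to describe the shift-invariant invariant laws of the double contact process and to prove convergence from shift-invariant initial laws. Our aim is to remove the assumption of shift-invariance without restricting the parameters or the dimension.

For the contact process alone this was achieved by Bezuidenhout and Grimmett \cite{BG90}. The difficulty lies in the cancellative component. One has to exclude that it survives by wandering off to infinity, or that it keeps leaving large holes around the origin. Most of the paper is devoted to this point.

\subsection{The processes of interest}

Let $d\geq1$ and $\Ti:=\{0,1\}^{\Z^d}$. We identify $x\in\Ti$ with the set $\{i:x(i)=1\}$, write $|x|$ for its cardinality, and denote the empty configuration by $\zero$ and the configuration $\{i\}$ by $e_i$. The symbol $\vee$ stands for the maximum and $\oplus$ for addition modulo 2. For nearest neighbours $i,j$ and $\ast\in\{\vee,\oplus\}$, the map $\mathtt{inf}^\ast_{ij}:\Ti\to\Ti$ replaces $x(j)$ by $x(i)\ast x(j)$. The map $\mathtt{dth}_i$ replaces $x(i)$ by $0$. Applying each $\mathtt{inf}^\ast_{ij}$ at rate $\la$ and each $\mathtt{dth}_i$ at rate $\de$ gives the contact process CP$(\la,\de)$ if $\ast=\vee$, and the cancellative contact process cCP$(\la,\de)$ if $\ast=\oplus$.

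The 2CP is the process $X=(X^1_t,X^2_t)_{t\geq0}$ on $\Ui:=\Ti\times\Ti$ in which, for each ordered pair of neighbours $(i,j)$ and each site $i$, the following maps are applied at the following non-negative rates:
\begin{center}
\small
\begin{tabular}{c|cccccc}
map&$(\mathtt{inf}^\vee_{ij},\mathtt{inf}^\oplus_{ij})$&$(\mathtt{inf}^\vee_{ij},\mathrm{id})$&$(\mathrm{id},\mathtt{inf}^\oplus_{ij})$&$(\mathtt{dth}_i,\mathtt{dth}_i)$&$(\mathtt{dth}_i,\mathrm{id})$&$(\mathrm{id},\mathtt{dth}_i)$\\[2pt]
\hline
rate&$\la$&$\la_\vee$&$\la_\oplus$&$\de$&$\de_\vee$&$\de_\oplus$
\end{tabular}
\end{center}
Its components are a CP$(\la+\la_\vee,\de+\de_\vee)$ and a cCP$(\la+\la_\oplus,\de+\de_\oplus)$. As in \cite{LS23}, we only exclude the case in which one of them never moves, by assuming
\begin{equation}\label{nondeg}
\la+\la_\vee+\de+\de_\vee>0\qquad\text{and}\qquad\la+\la_\oplus+\de+\de_\oplus>0.
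\end{equation}
Likewise, for a single CP or cCP we assume $\la+\de>0$. We write $\P^x$ for the law of a process started in $x$, and $\Ui_{\rm fin}$ for the set of pairs of finite configurations. A $\Ti$-valued process \emph{dies out} if it hits the trap $\zero$ and \emph{survives} otherwise. Infinite initial states survive almost surely. For a 2CP $X$ we set
\[
I(X):=\big\{k\in\{1,2\}:X^k\text{ survives}\big\}.
\]

\subsection{The basic duality relation}

For $x=(x_1,x_2)\in\Ui$ and $y=(y_1,y_2)\in\Ui_{\rm fin}$ let
\[
\psib(x,y):=1_{\{x_1\cap y_1=\emptyset\}}\,(-1)^{|x_2\cap y_2|}.
\]
If $X$ and $Y$ are independent 2CPs with the same parameters and $Y_0=y\in\Ui_{\rm fin}$, then by \cite[Proposition~2]{LS23}
\begin{equation}\label{dual}
\E\big[\psib(X_{t+t'},y)\big]=\E\big[\psib(X_t,Y_{t'})\big]\qquad(t,t'\geq0).
\end{equation}
By \cite[Lemma~3]{LS23}, a law on $\Ui$ is determined by the integrals of the continuous functions $\psib(\,\cdot\,,y)$, $y\in\Ui_{\rm fin}$. Since $\Ui$ is compact in the product topology, these functions also suffice to test weak convergence, which we denote by $\Rightarrow$.

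\subsection{Long-time behaviour}\label{S:long}

We first recall the known results that we use. The CP has an upper invariant law $\bar\nu$, under which a finite set $y$ is vacant with probability $\P^y[\text{the CP dies out}]$. The complete convergence theorem (\cite{BG90}, see also \cite[Section~I.2]{Lig99}) says that a CP $X$ satisfies
\begin{equation}\label{CPcc}
\P^x[X_t\in\,\cdot\,]\Asto{t}\P^x[X\text{ dies out}]\,\de_{\zero}+\P^x[X\text{ survives}]\,\bar\nu\qquad(x\in\Ti).
\end{equation}
If one of the two rates vanishes, this is elementary.

Now let $X$ be a cCP$(\la,\de)$. Bramson, Ding and Durrett \cite[Theorems~1.2 and~1.3]{BDD91} proved that from every shift-invariant initial law without an atom at $\zero$, the law of $X_t$ converges to an invariant law $\dot\nu$ given by
\begin{equation}\label{nudot}
\int(-1)^{|x\cap y|}\,\dot\nu(\mathrm{d}x)=\P^y[X\text{ dies out}]\qquad(|y|<\infty).
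\end{equation}
For $\de=0$, the law $\dot\nu$ is the product measure with density $1/2$, and it is the limit from every initial state other than $\zero$ (\cite[Theorem~1.3]{BDD91}, see also \cite{Sud90}). For $\la,\de>0$ and finite $x$, \cite[Lemma~2.1]{BDD91} gives
\begin{equation}\label{growth}
\P^x\big[X\text{ dies out, or }|X_t|\to\infty\text{ as }t\to\infty\big]=1.
\end{equation}

Finally, \cite[Theorem~5]{LS23} says that the 2CP has an invariant law $\nu$ for which $\int\psib(x,y)\,\nu(\mathrm{d}x)=\P^y[I(X)=\emptyset]$ for all $y\in\Ui_{\rm fin}$, and that $\nu$ is the limit from each shift-invariant initial law under which both components are almost surely nonzero. We set
\[
\nu_\emptyset:=\de_{\zero}\otimes\de_{\zero},\qquad\nu_{\{1\}}:=\bar\nu\otimes\de_{\zero},\qquad\nu_{\{2\}}:=\de_{\zero}\otimes\dot\nu,\qquad\nu_{\{1,2\}}:=\nu.
\]
These four invariant laws, which need not be distinct, satisfy
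\begin{equation}\label{nuI}
\int\psib(x,y)\,\nu_I(\mathrm{d}x)=\P^y\big[I(X)\cap I=\emptyset\big]\qquad\big(I\subset\{1,2\},\ y\in\Ui_{\rm fin}\big).
\end{equation}
Our main result is the following.

\begin{theorem}[Complete convergence]\label{T:main}
Let $X$ be a \emph{2CP} on $\Z^d$, $d\geq1$, with parameters satisfying \eqref{nondeg} and with an arbitrary initial law. Then
\[
\P[X_t\in\,\cdot\,]\Asto{t}\sum_{I\subset\{1,2\}}\P[I(X)=I]\,\nu_I.
\]
In particular, every invariant law of the \emph{2CP} is a convex combination of the laws $\nu_I$.
\end{theorem}

Thus the law of $X_t$ tends to $\nu$ whenever both components are initially infinite. This contains the convergence statement of \cite[Theorem~5]{LS23}. Taking the second marginal shows that the cCP satisfies \eqref{CPcc}, with $\dot\nu$ in place of $\bar\nu$, for all values of its parameters.

Let $\theta(\la,\de)$ be the probability that the cCP$(\la,\de)$ started in $e_0$ survives. The new input for Theorem~\ref{T:main} is that a surviving cCP is, at every large time, likely to be found near any given site.

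\begin{proposition}[Survival is local]\label{P:local}
Let $X$ be a \emph{cCP}$(\la,\de)$ with $\theta(\la,\de)>0$. For each $a>0$ there is an $r\in\N$ such that
\[
\limsup_{t\to\infty}\P^x\big[X_t\neq\zero,\ X_t\cap(i+[-r,r]^d)=\emptyset\big]\leq a\qquad(x\in\Ti,\ i\in\Z^d).
\]
\end{proposition}

The proof also gives information on the phase transition. Since $\theta$ is not known to be monotone, two critical values are considered in \cite{LS23}. In terms of $\theta$ they are
\[
\la^-_{\rm cCP}:=\inf\{\la:\theta(\la,1)>0\},\qquad\la^+_{\rm cCP}:=\sup\{\la:\theta(\la,1)=0\},
\]
and both lie in $(0,\infty)$.

\begin{theorem}[Extinction at criticality]\label{T:crit}
For each $d\geq1$, the function $\theta$ is continuous on $(0,\infty)^2$. In particular, $\theta(\la^-_{\rm cCP},1)=\theta(\la^+_{\rm cCP},1)=0$.
\end{theorem}

We do not settle whether $\la^-_{\rm cCP}=\la^+_{\rm cCP}$, and our proofs do not depend on it.

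Complete convergence has been proved for several other systems with annihilation, in parameter ranges where a comparison with oriented percolation can be verified directly; see \cite{SS08,CP14,BCC24}. For the cCP, survival was obtained in \cite{BDD91} for small $\de/\la$ by perturbing the case $\de=0$. Here we derive the percolation comparison from survival alone. The idea of doing so by repeatedly creating seeds and steering them is due to Bezuidenhout and Grimmett \cite{BG90}, and was extended to attractive spin systems in \cite{BG94}. These papers rely on monotonicity and the FKG inequality. Already the lack of the latter is a serious obstacle, as discussed for the contact process with stirring in \cite[Section~8.2]{MMS25}.

We replace monotonicity by linearity. Our seeds are boxes that carry a uniformly distributed configuration, and the chance that the offspring of such a seed hits a given set can only increase when an independent configuration is added modulo 2. We replace the FKG inequality by an estimate saying that, along a sequence of scales, the width of this offspring is comparable to its displacement with probability bounded below. One can then choose between new seeds that are far apart, which by symmetry produces a drift in any desired direction. The last step, from Proposition~\ref{P:local} to Theorem~\ref{T:main}, is a parity argument of the kind used in \cite{BDD91,SS08,CP14,LS23}.

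\subsection{Outline}

Section~\ref{S:seeds} introduces seeds, and Section~\ref{S:width} contains the estimate on the width. In Section~\ref{S:block} we formulate the finite-size condition, deduce it from survival and prove Proposition~\ref{P:local}. Theorem~\ref{T:main} is proved in Section~\ref{S:main} and Theorem~\ref{T:crit} in Section~\ref{S:surv}. A standard contour estimate is deferred to Appendix~\ref{S:app}.

\section{Seeds}\label{S:seeds}

In Sections~\ref{S:seeds}--\ref{S:block}, $X$ is a cCP$(\la,\de)$ with $\la,\de>0$ unless stated otherwise. Distances and diameters refer to the Euclidean norm $\|\cdot\|$, with $\diam\emptyset:=0$, and $B_L:=\{i\in\Z^d:\|i\|\leq L\}$. Ties between sites are broken by a fixed enumeration. Let $\Sym$ be the group of signed permutations of the coordinates. If $g$ is uniform on $\Sym$, $u\in\R^d$ is a unit vector and $h\in\R^d$, then
\begin{equation}\label{sym}
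\E[u\cdot gh]=0,\qquad\E\big[(u\cdot gh)^2\big]=\|h\|^2/d,\qquad\E|u\cdot gh|\geq\|h\|/d,
\end{equation}
where the last bound follows from the second formula and $|u\cdot gh|\leq\|h\|$.

\subsection{Mixing cells}

We use the graphical representation: \emph{arrows} from $i$ to $j$ and \emph{deaths} at $i$ mark the Poisson times at which $\mathtt{inf}^\oplus_{ij}$ and $\mathtt{dth}_i$ are applied. Those in $(t,t']$ define a map $M_{t,t'}:\Ti\to\Ti$ that is linear over $\F=\{0,1\}$, and $X_t=M_{0,t}X_0$. For $C\subset\Z^d$, let $\F^C$ be the space of configurations contained in $C$.

Ones spread only along time-ordered paths of arrows. The probability that, during a given time interval of length $t$, such a path starts in $B_{L+1}$ and makes $k=\lceil cL\rceil$ steps is at most
\begin{equation}\label{speed}
|B_{L+1}|\,(2d\la t)^k/k!,
\end{equation}
which tends to zero as $L\to\infty$ for fixed $c,t>0$.

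\begin{lemma}[All linear maps occur]\label{L:control}
Let $C\subset\Z^d$ be a cube. The composition of the deaths in $C$ and the arrows inside $C$ during a unit time interval equals any given linear map of $\F^C$ with positive probability. For invertible maps this remains true if $\de=0$.
\end{lemma}

\begin{proof}
For distinct $i,j\in C$, let $E_{ij}$ add $x(i)$ to $x(j)$. For distinct $i,j,k$ one has $(E_{ij}E_{jk})^2=E_{ik}$, so every $E_{ik}$ is a composition of nearest-neighbour maps. By Gaussian elimination, every invertible map is a composition of maps $E_{ik}$. Every linear map is a coordinate projection composed on both sides with invertible maps, and deaths give the projections. Finally, each finite sequence of arrows and deaths has positive probability.
\end{proof}

Fix $n\geq1$, and let $Q:=\{-n,\ldots,n\}^d$ and $\Ga:=(2n+1)\Z^d$. The \emph{cells} $Q_z:=z+Q$, $z\in\Ga$, partition $\Z^d$. For an integer $t\geq1$, the \emph{inner noise} of $(z,t)$ consists of the deaths in $Q_z$ and the arrows inside $Q_z$ during $(t-1,t]$. It defines a linear map $m_{z,t}$ of $\F^{Q_z}$. If $m_{z,t}=m$, we \emph{flag} $(z,t)$ with probability
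\[
\min\nolimits_{m'}\P[m_{z,t}=m']\,\big/\,\P[m_{z,t}=m],
\]
using independent extra randomness; the minimum is over all linear maps. By Lemma~\ref{L:control}, flags have positive probability, and given that $(z,t)$ is flagged, $m_{z,t}$ is uniform on the set of all linear maps. We refer to arrows, deaths and flags together as the \emph{noise}.

We call $(z,t)$ \emph{mixing} if it is flagged and no arrow during $(t-1,t]$ has exactly one endpoint in $Q_z$. This has a probability $p=p(n,\la,\de)>0$. We set
\[
\Sigma_t:=\{z\in\Ga:(z,t)\text{ is mixing}\},\qquad\Sigma_t(x):=\{z\in\Sigma_t:x\cap Q_z\neq\emptyset\}.
\]
Cells of the same colour in a checkerboard colouring are mixing independently, so
\begin{equation}\label{hit}
\P[\Sigma_t(x)=\emptyset]\leq(1-p)^{|x|/(2|Q|)}\qquad(x\in\Ti).
\end{equation}
The elements of $\Sigma_t(X_{t-1})$ are the \emph{seeds of $X$ at time $t$}. Let $\Fi_t$ be generated by $X_0$ and the noise up to time $t$. The seeds at time $t$ are measurable with respect to the smaller $\sigma$-field $\Fi^-_t:=\sigma(\Fi_{t-1},\Sigma_t)$.

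\begin{lemma}[Seeds are uniform]\label{L:seed}
Let $t\geq1$ be an integer and let $\De\subset\Ga$ be finite. Let $\Gi\supset\Fi_t^-$ be generated by $X_0$, all flags, and all arrows and deaths except the inner noise of $(z,t)$, $z\in\De$. On the event $\De\subset\Sigma_t(X_{t-1})$ one has
\[
X_t=x'\oplus\bigoplus_{z\in\De}\xi_z,\qquad\xi_z:=X_t\cap Q_z,
\]
where $x'$ is $\Gi$-measurable and, given $\Gi$, the $\xi_z$ are independent and uniform on $\F^{Q_z}$.
\end{lemma}

\begin{proof}
During $(t-1,t]$ these cells do not interact with their complement. Hence $x'$ does not depend on their inner noise, and $\xi_z=m_{z,t}(X_{t-1}\cap Q_z)$. A uniform linear map sends a nonzero vector to a uniform vector.
\end{proof}

We also use this lemma for random $t$ and $\De$ selected on the basis of $\Fi_t^-$, by decomposing according to their countably many values. The next lemma is our substitute for monotonicity.

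\begin{lemma}[A background can only help]\label{L:coset}
Let $w$ be uniform on a finite linear subspace $V\subset\Ti$, let $\De\subset\Ga$ be finite, and let $\phi:\De\to\R$. For each $x\in\Ti$, the random variable
\[
\min\big\{\phi(z):z\in\De,\ (x\oplus w)\cap Q_z\neq\emptyset\big\}
\]
is stochastically smaller than the same variable for $x=\zero$. Here $\min\emptyset$ may be any constant in $[\max\phi,\infty]$.
\end{lemma}

\begin{proof}
For $C\subset\Z^d$, the set $\{w\in V:(x\oplus w)\cap C=\emptyset\}$ is empty or a coset of $\{w\in V:w\cap C=\emptyset\}$. Hence $\P[(x\oplus w)\cap C=\emptyset]\leq\P[w\cap C=\emptyset]$. Apply this to the union $C$ of the cells on which $\phi$ is at most a given level.
\end{proof}

\subsection{The offspring of a seed}\label{S:offspring}

In this subsection we assume $\theta:=\theta(\la,\de)>0$. Let $\xi$ be uniform on $\F^Q$ and independent of the noise, and define
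\[
Z_t:=M_{0,t}\,\xi,\qquad S_t:=\bigcup_{i\in Q}M_{0,t}\,e_i.
\]
Given the noise, $Z_t$ is uniform on the subspace $M_{0,t}\F^Q$, whose support is $S_t$. Thus $Z_t\subset S_t$, each site of $S_t$ lies in $Z_t$ with conditional probability $1/2$, and any two sites of $S_t$ both do so with conditional probability at least $1/4$. The set $S_t$ changes by one site at a time, and each new site is a neighbour of an old one. We define
\[
\tau_L:=\inf\{t\geq0:S_t\not\subset B_L\},\qquad\sigma_L:=\inf\{t\geq0:\diam S_t\geq L\}.
\]

\begin{lemma}[Large seeds survive]\label{L:large}
One has $\P[Z\text{ dies out}]\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Averaging \eqref{nudot} over $y\in\F^Q$ gives $\P[Z\text{ dies out}]=\dot\nu(\{x:x\cap Q=\emptyset\})$, which decreases to $\dot\nu(\{\zero\})$. Since $\theta>0$, \eqref{nudot} shows that $\dot\nu\neq\de_{\zero}$. The law $\dot\nu(\,\cdot\mid x\neq\zero)$ is invariant, shift-invariant and has no atom at $\zero$. By the convergence result of \cite{BDD91} it equals $\dot\nu$, so $\dot\nu(\{\zero\})=0$.
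\end{proof}

Given $\eps\in(0,1/4)$, we use Lemma~\ref{L:large} and \eqref{growth} to choose first $n$, then $N$ and then an integer $s\geq2$ such that
\begin{gather}
\P[Z\text{ dies out}]\leq\eps/4,\qquad(1-p)^{N/(2|Q|)}\leq\eps/4,\label{par1}\\
\P\big[|Z_t|\geq N\ \forall t\geq s-1\big]\geq1-\eps/2,\qquad\P\big[|M_{0,t}e_0|\geq2N\ \forall t\geq s-2\big]\geq\theta/2.\label{par2}
\end{gather}
From now on, ``$L$ large'' means larger than a constant that may depend on $\eps,n,N,s$. It always includes $n\sqrt d+1\leq L/8$.

A bounded integer-valued function $\rho$ of the noise is \emph{$L$-admissible} if $\rho-1$ is a stopping time and $s\leq\rho\leq\tau_L+2s$. For such $\rho$ we define the set of \emph{new seeds}
\[
H_\rho:=\begin{cases}\Sigma_\rho(Z_{\rho-1})&\text{if }\tau_{2L}>\rho-1,\\ \emptyset&\text{otherwise.}\end{cases}
\]
For large $L$ one has $H_\rho\subset B_{3L}$. We call $\rho$ \emph{symmetric} if it is unchanged when an element of $\Sym$ is applied to the noise. In that case the law of $H_\rho$ is invariant under $\Sym$.

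\begin{lemma}[New seeds exist]\label{L:step}
For large $L$, every $L$-admissible $\rho$ satisfies $\P[\tau_{2L}\leq\rho]\leq\eps/4$ and $\P[H_\rho=\emptyset]\leq\eps$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{speed} and the strong Markov property at $\tau_L$. By \eqref{par2}, $\P[|Z_{\rho-1}|<N]\leq\eps/2$. Since $\Sigma_\rho$ is independent of $\Fi_{\rho-1}$ and distributed as $\Sigma_1$, the second bound now follows from \eqref{hit} and \eqref{par1}.
\end{proof}

Let $z$ be a seed of $X$ at time $t$. The configuration $\xi_z$ and the noise after time $t$, both seen from $(z,t)$, define a copy of $(Z,S)$ whose conditional law given $\Fi_t^-$ is the one above. We call it the copy \emph{attached} to the seed. Let $\rho$ be $L$-admissible for this copy. By Lemma~\ref{L:seed} with $\De=\{z\}$,
\[
X_{t+\rho-1}=M_{t,t+\rho-1}\,x'\oplus M_{t,t+\rho-1}\,\xi_z,
\]
and given $\Gi$, the only randomness left is that of $\xi_z$. Lemma~\ref{L:coset} therefore shows that, given $\Gi$, for any function $\phi$,
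\begin{equation}\label{dom}
\min\big\{\phi(z'):z'\in\Sigma_{t+\rho}(X_{t+\rho-1})\cap(z+B_{3L})\big\}\ \text{ is stochastically smaller than }\min_{h\in H_\rho}\phi(z+h).
\end{equation}

\section{Width versus displacement}\label{S:width}

We continue to assume $\theta>0$. If the offspring of a seed moved as a narrow cloud, there would be nothing to steer. In this section we exclude that behaviour. It is important that the constant $\eta$ below does not depend on $\eps$.

\begin{proposition}[The offspring is wide]\label{P:width}
There are $\eta,\eps_0\in(0,1/10)$, depending only on $d$, such that for each $\eps\leq\eps_0$ there are arbitrarily large $L$ with $\P[\sigma_{\eta L}<\tau_L]\geq\eta$.
\end{proposition}

We fix the constants in advance. Let
\[
K:=10^{10},\qquad k_0:=4K^{3/2},\qquad\kappa:=\frac1{40000\,d},\qquad C_0:=\frac{6K^{3/2}}{\kappa},
\]
choose an integer $l$ with $K^{3l/2}>8C_0$, and set $\eta:=K^{-l}/2$ and $\eps_0:=\min\{1/(100k_0),\kappa/2\}$. For the rest of the section we fix $\eps\leq\eps_0$ and assume, aiming at a contradiction, that
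\begin{equation}\label{narrow}
\P[\sigma_{\eta L}<\tau_L]<\eta\qquad\text{for all large }L.
\end{equation}
We first show that the cloud then moves slowly. Next we show that two of its seeds drift apart, which makes it wide before it has moved far.

For large $L$, the law of $\tau_L$ has no finite atoms, and $\P[\tau_L<\infty]>1/2$ by \eqref{growth} and \eqref{par1}. Let $T(L)>0$ be the smallest number with $\P[\tau_L\leq T(L)]=1/2$. The function $T$ is non-decreasing.

\begin{lemma}[A narrow cloud is slow]\label{L:slow}
Under \eqref{narrow}, $T(KL)\geq K^{3/2}\,T(L)$ for all large $L$.
\end{lemma}

\begin{proof}
Suppose that $L$ is large and $T(KL)<K^{3/2}T(L)$. We follow a sequence $(z_j,t_j)$ of seeds of $Z$. We start with $(z_0,t_0):=(0,0)$, which we treat as a seed whose attached copy is $(Z,S)$ itself. Step $j$ is as follows. In the copy attached to $(z_j,t_j)$ we take the symmetric $L$-admissible time $\rho:=\lceil\tau_L\wedge T(L)\rceil+s$. We set $t_{j+1}:=t_j+\rho$ and let $z_{j+1}$ be a seed of $Z$ at time $t_{j+1}$ of minimal norm. If there is no seed in $B_{KL/4}$, we abort.

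Let $\phi(z):=1\wedge(4\|z\|/(KL))^2$, and give $\phi(z_j)$ the value $1$ once we have aborted. A uniformly chosen element of $H_\rho$ has a symmetric law and norm at most $3L$. Thus \eqref{dom} and Lemma~\ref{L:step} give
\[
\E\big[\phi(z_{j+1})\,\big|\,\Fi^-_{t_j}\big]\leq\phi(z_j)+144/K^2+\eps.
\]
The probability of aborting within $k_0$ steps is hence at most $k_0(144/K^2+\eps)\leq0.02$.

Call a step \emph{regular} if its attached copy satisfies $\tau_{2L}>\rho$ and $S_\rho\neq\emptyset$, and \emph{long} if it satisfies $\tau_L>T(L)$. Given $\Fi^-_{t_j}$, step $j$ is regular with probability at least $1-\eps$ and long with probability $1/2$. Whether it is long is known in $\Fi^-_{t_{j+1}}$. By a union bound and Chebyshev's inequality, with probability at least $1-0.02-k_0\eps-4/k_0\geq0.95$, the first $k_0$ steps are all carried out and regular, and at least $k_0/4=K^{3/2}$ of them are long. In that case $t_{k_0}>T(KL)$.

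Let $\zeta:=\inf\{t:Z_t\not\subset B_{KL}\}$. Each site of $S_t$ lies in $Z_t$ with probability $1/2$ given the noise, so $\P[\zeta\leq T(KL)]\geq1/4$. Consequently, the disjoint events
\[
E_j:=\{\text{step $j$ is carried out and regular, and }t_j<\zeta\leq t_{j+1}\}\qquad(0\leq j<k_0)
\]
have total probability at least $1/5$.

Fix $j$ and a value $(z,t)$ of $(z_j,t_j)$. Let $\Gi$ be as in Lemma~\ref{L:seed} with $\De=\{z\}$; for $j=0$ let it be generated by the noise. If the step is regular, then up to time $t_{j+1}$ the restriction of $Z$ to the complement of $z+B_{2L}\subset B_{KL/2}$ is determined by $\Gi$. So $\Gi$ determines whether $E_j$ occurs and, if so, the value of $\zeta$. At time $\zeta$ the support of $M_{t,\zeta}\F^{Q_z}$ is a nonempty subset of $B_{KL/2}$. Given $\Gi$, each of its sites lies in $Z_\zeta$ with probability $1/2$. As $Z_\zeta$ also has a site outside $B_{KL}$, we obtain
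\[
\P\big[\zeta<\infty,\ \diam Z_\zeta\geq KL/2\big]\geq1/10.
\]
On this event $\sigma_{KL/2}\leq\zeta$. For $t\leq\sigma_{KL/2}$, the set $S_t$ has diameter at most $KL/2+1$ and contains the nonempty set $Z_t\subset B_{KL+1}$, so $S_t\subset B_{2KL}$. Therefore $\P[\sigma_{KL/2}<\tau_{2KL}]\geq1/10$, which contradicts \eqref{narrow} at scale $2KL$.
\end{proof}

For integers $t\geq1$, let $D_t:=\diam\Sigma_t(Z_{t-1})$ be the diameter of the set of seeds of $Z$.

\begin{lemma}[Two seeds drift apart]\label{L:pair}
Under \eqref{narrow} there is a $D_\ast$ with the following property. For each $t$, on the event $D_t\geq D_\ast$, there is an integer-valued $\rho$ such that $t+\rho-1$ is a stopping time, $2\leq\rho\leq2T(D_t)$, and
\[
\E\big[(D_{t+\rho}\wedge2D_t)^{5/4}\,\big|\,\Fi_t^-\big]\geq(1+\kappa)D_t^{5/4}.
\]
\end{lemma}

\begin{proof}
We condition on $\Fi_t^-$ throughout. Let $z,z'$ be seeds at distance $D:=D_t$, and put $L:=D/10$ and $u:=(z-z')/D$. Primes refer to the copy attached to $z'$. The time
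\[
\rho:=\lceil\tau_L\wedge\tau'_L\wedge T(L)\rceil+s
\]
is $L$-admissible for both copies. Since $T(L)\to\infty$ by Lemma~\ref{L:slow}, we have $\rho\leq2T(D)$ if $D_\ast$ is large. Let $H,H'$ be the two sets of new seeds and let $F$ be the event that both are nonempty, so that $\P[F]\geq1-2\eps$. On $F$, choose $h\in H$ and $h'\in H'$ uniformly and independently, and put $Y:=u\cdot(h-h')$. Then $|Y|\leq0.6D$. We claim that
\begin{equation}\label{pairdom}
\E\big[(D_{t+\rho}\wedge2D)^{5/4}\big]\geq\E\big[(D+Y)^{5/4};F\big].
\end{equation}
Let $G$ be the maximum of $u\cdot(y-z)$ over the seeds $y\in z+B_{3L}$ of $Z$ at time $t+\rho$, and let $G'$ be the maximum of $-u\cdot(y-z')$ over those in $z'+B_{3L}$, with $\max\emptyset:=-\infty$. Then $D_{t+\rho}\wedge2D\geq(D+G+G')^+$. Condition on $\Gi$ from Lemma~\ref{L:seed} with $\De=\{z,z'\}$. On the $\Gi$-measurable event $\{\tau_{2L}\wedge\tau'_{2L}>\rho-1\}$, which contains $F$, the variable $G$ depends only on $\xi_z$ and $G'$ only on $\xi_{z'}$. So they are conditionally independent, and by Lemma~\ref{L:coset} they dominate $\max_{y\in H}u\cdot y$ and $\max_{y\in H'}(-u\cdot y)$, which are conditionally independent as well. This proves \eqref{pairdom}.

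The triple $(\rho,H,H')$ is determined by $\xi_z,\xi_{z'}$ and the noise in the disjoint balls $z+B_{4L}$ and $z'+B_{4L}$. Applying $g\in\Sym$, centred at $z$, to $\xi_z$ and to the noise in the first ball preserves the law, leaves $\rho$ and $H'$ unchanged, and turns $H$ into $gH$. The same holds with $z$ and $z'$ interchanged. By \eqref{sym},
\begin{equation}\label{moments}
\E[Y;F]=0,\qquad\E[Y^2;F]=d^{-1}\,\E\big[\|h\|^2+\|h'\|^2;F\big].
\end{equation}

We have $\P[\tau_L\wedge\tau'_L\leq T(L)]\geq1/2$. From this event we remove three events: $F^{\rm c}$; the event that $\sigma_{2\eta L}<\tau_{2L}$ in one of the copies; and the event that, in one of the copies, a path of arrows from $B_{L+1}$ makes at least $L/8$ steps during $(\tau_L,\tau_L+2s]$. By \eqref{narrow} and \eqref{speed}, for large $D_\ast$ the remainder has probability at least $1/2-2\eta-3\eps\geq1/4$. On the remainder, suppose for instance that $\tau_L\leq\tau'_L$. Then $S_{\tau_L}$ has a site outside $B_L$ and diameter less than $2\eta L\leq L/4$. Hence $S_{\rho-1}$ misses $B_{5L/8}$, and $\|h\|\geq L/2$. So \eqref{moments} gives
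\[
\E[Y^2;F]\geq\frac{L^2}{16d}=\frac{D^2}{1600\,d}.
\]
Since $(1+y)^{5/4}\geq1+\frac54y+\frac1{12}y^2$ for $|y|\leq0.6$, the right-hand side of \eqref{pairdom} is at least $D^{5/4}\big(1-2\eps+1/(19200\,d)\big)\geq(1+\kappa)D^{5/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:width}]
Assume \eqref{narrow}. Enlarging $D_\ast$ if necessary, we get from Lemma~\ref{L:slow} and the monotonicity of $T$ that
\begin{equation}\label{Tgrowth}
T(D)\leq K^{3/2}(D/W)^{3/2}\,T(W)\qquad(D_\ast\leq D\leq W).
\end{equation}
Let $W\geq D_\ast$ be large and set
\[
f_t:=\begin{cases}\big((D_t\vee D_\ast)\wedge2W\big)^{5/4}&\text{if }Z_{t-1}\neq\zero,\\(2W)^{5/4}&\text{if }Z_{t-1}=\zero.\end{cases}
\]
We define stopping times $1=t_0<t_1<\cdots$ of the filtration $(\Fi_t^-)$. If $D_{t_k}\geq W$ or $Z_{t_k-1}=\zero$, we stop. Otherwise we put $t_{k+1}:=t_k+\rho$ with $\rho$ from Lemma~\ref{L:pair} if $D_{t_k}\geq D_\ast$, and $t_{k+1}:=t_k+2$ if $D_{t_k}<D_\ast$. We claim that, until we stop,
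\begin{equation}\label{cost}
t_{k+1}-t_k\leq\frac{2K^{3/2}\,T(W)}{\kappa\,W^{5/4}}\ \E\big[f_{t_{k+1}}-f_{t_k}\,\big|\,\Fi^-_{t_k}\big].
\end{equation}
If $D_{t_k}\geq D_\ast$, the conditional expectation is at least $\kappa D_{t_k}^{5/4}$, and \eqref{cost} follows from $\rho\leq2T(D_{t_k})$ and \eqref{Tgrowth}.

If $D_{t_k}<D_\ast$, then $f_{t_k}$ has the smallest possible value. Either $Z_{t_k}=\zero$, or some cell meets $Z_{t_k}$. In the second case, take a cube of fixed size around this cell that contains two cells with centres at distance at least $2D_\ast$. By Lemma~\ref{L:control}, with probability at least some $q>0$ that does not depend on $W$ or on the configuration, the cube is full at time $t_k+1$ and both cells are mixing at time $t_k+2$. In both cases $f_{t_k+2}\geq(2D_\ast)^{5/4}\geq f_{t_k}+1$ with probability at least $q$. Since $T(W)/W^{5/4}\to\infty$ by \eqref{Tgrowth}, we obtain \eqref{cost} for large $W$.

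We sum \eqref{cost} and use $0\leq f_t\leq(2W)^{5/4}$. This shows that the procedure stops at a time $t_\infty$ with $\E[t_\infty]\leq1+5K^{3/2}T(W)/\kappa\leq C_0T(W)$. If $Z$ survives, then $\diam Z_{t_\infty-1}\geq W-2n\sqrt d\geq W/2$. By Markov's inequality and \eqref{par1},
\[
\P\big[\sigma_{W/2}\leq8C_0T(W)\big]\geq3/4.
\]
On the other hand, Lemma~\ref{L:slow} gives $T(K^lW)>8C_0T(W)$, so $\P[\tau_{K^lW}>8C_0T(W)]\geq1/2$. Hence $\P[\sigma_{W/2}<\tau_{K^lW}]\geq1/4$. As $W/2=\eta K^lW$, this contradicts \eqref{narrow}.
\end{proof}

\section{Comparison with oriented percolation}\label{S:block}

\subsection{A finite-size condition}

In this subsection $n\geq1$ is arbitrary and survival is not assumed. We need to follow many seeds at once, each with its own stopping times. It is convenient to do this by backward recursion.

A \emph{task} is a triple $(\De,A,R)$ with $A\subset\De\subset\Ga$ finite and $R\geq1$ an integer. The aim is to produce a seed in $A$ at time $R$ while working inside $[\De]:=\bigcup_{z\in\De}Q_z$. For $0\leq t\leq R$, $z\in\De$ and linear subspaces $V\subset\F^{[\De]}$, we define numbers $v_t(z),U_t(V)\in[0,1]$ as follows. We start with $v_R(z):=1_{\{z\notin A\}}$ and $U_R:=1$. For $t<R$, let $w$ be uniform on $V$ and independent of the noise, and let $E_t(V)$ be the event that $M_{t,t'}V\subset\F^{[\De]}$ for all $t'\in[t,t+1]$. With $\min\emptyset:=1$, we set
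\begin{equation}\label{DP}
\begin{aligned}
U^{\rm new}_t(V)&:=\E\big[\min\{v_{t+1}(z):z\in\Sigma_{t+1}(w)\}\big],\\
U^{\rm wait}_t(V)&:=\E\big[U_{t+1}(M_{t,t+1}V);E_t(V)\big]+\P\big[E_t(V)^{\rm c}\big],\\
U_t(V)&:=U_t^{\rm new}(V)\wedge U_t^{\rm wait}(V),\qquad v_t(z):=U_t\big(\F^{Q_z}\big).
\end{aligned}
\end{equation}
The next lemma shows that these numbers bound the probability of failure, whatever happens outside $[\De]$, and that the bounds multiply.

\begin{lemma}[Product bound]\label{L:product}
Let $(\De_j,A_j,R)$, $j\in J$, be finitely many tasks such that the sets $[\De_j]$ have mutual distances greater than $1$, and let $U^j,v^j$ be the corresponding functions. Let $x\in\Ti$ and let the $w_j$ be independent and uniform on subspaces $V_j\subset\F^{[\De_j]}$. If $X$ is started at an integer time $t<R$ in $x\oplus\bigoplus_{j}w_j$, then
\[
\P\big[\Sigma_R(X_{R-1})\cap A_j=\emptyset\ \forall j\in J\big]\leq\prod_{j\in J}U^j_t(V_j).
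\]
\end{lemma}

\begin{proof}
We use backward induction on $t$. Let $J'$ be the set of those $j$ for which the minimum defining $U^j_t(V_j)$ is attained by the option ``new''. For $j\in J'$, let
\[
\chi_j:=\min\big\{v^j_{t+1}(z):z\in\Sigma_{t+1}(x\oplus w_j)\cap\De_j\big\},
\]
and let $z_j$ be a minimiser if there is one. For $j\notin J'$, let $E_j$ be the event $E_t(V_j)$ of the $j$-th task, and let $\chi_j$ be $U^j_{t+1}(M_{t,t+1}V_j)$ on $E_j$ and $1$ otherwise.

Each $\chi_j$ is a function of $w_j$, the deaths and flags in $[\De_j]$, and the arrows with at least one endpoint in $[\De_j]$. Hence the $\chi_j$ are independent. Moreover $\E[\chi_j]\leq U^j_t(V_j)$, by Lemma~\ref{L:coset} for $j\in J'$ and by definition otherwise. It therefore suffices to bound the probability in question by $\E[\prod_j\chi_j]$.

If $t=R-1$, then $J'=J$ and $\prod_j\chi_j$ is the indicator of the event. Let $t<R-1$. We condition on the $w_j$ with $j\in J'$, on all noise in $(t,t+1]$ except the inner noise of the pairs $(z_j,t+1)$, and on the $w_j$ for those $j\notin J'$ for which $E_j$ fails. The $z_j$ were selected without looking at their inner noise beyond the flags. Thus, as in Lemma~\ref{L:seed}, $X_{t+1}$ is conditionally the sum of a fixed configuration and of independent uniform elements of the following spaces: $\F^{Q_{z_j}}$ for each $j\in J'$ for which $z_j$ exists, and $M_{t,t+1}V_j$ for each $j\notin J'$ for which $E_j$ occurs. All other $j$ have $\chi_j=1$. By the induction hypothesis for the tasks just listed, the conditional probability of the event is at most $\prod_j\chi_j$.
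\end{proof}

Given $\La>0$ and $c\in\R^d$, we write
\[
\De(c):=\{z\in\Ga:\|z-c\|\leq4\La\},\qquad A(c):=\{z\in\Ga:\|z-c\|\leq\La\}.
\]
For $\alpha\in(0,1)$, our finite-size condition reads as follows.
\begin{itemize}
\item[$({\rm B}_\alpha)$] There are $n\geq1$, $\La\geq n\sqrt d+1$ and $R\geq1$ such that for each $c\in\R^d$, the task $(\De(c),A(c),R)$ satisfies $v_0(z)<\alpha$ for all $z\in\Ga$ with $\|z-c\|\leq2\La$.
\end{itemize}

\begin{proposition}[Consequence of the finite-size condition]\label{P:compare}
For each $a>0$ there is an $\alpha\in(0,1)$, depending only on $a$ and $d$, such that $({\rm B}_\alpha)$ implies, for all $N',r'\in\N$ and $i\in\Z^d$,
\[
\limsup_{j\to\infty}\ \sup_{x:\,|x\cap B_{r'}|\geq N'}\P^x\big[X_{jR}\cap(i+B_{3\La})=\emptyset\big]\leq a+(1-p)^{N'/(2|Q|)}.
\]
\end{proposition}

\begin{proof}
Put $c_k:=\La k/d$ for $k\in\Z^d$. Every point of $\R^d$ is within distance $\La$ of some $c_k$. Let $O_j$ be the set of those $k$ for which $X$ has a seed in $A(c_k)$ at time $1+jR$. For $O\subset\Z^d$ and finite $\Theta\subset\Z^d$, let $e(O,\Theta)$ count the pairs $(k',k)\in O\times\Theta$ with $\|k'-k\|\leq1$. With $\beta:=\alpha^{1/((2d+1)(10d)^d)}$, we claim that
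\begin{equation}\label{avoid}
\P\big[O_{j+1}\cap\Theta=\emptyset\,\big|\,\Fi^-_{1+jR}\big]\leq\beta^{\,e(O_j,\Theta)}.
\end{equation}
Indeed, at least $e(O_j,\Theta)/(2d+1)$ points $k\in\Theta$ are within distance $1$ of $O_j$. For each of them, $X$ has a seed within distance $2\La$ of $c_k$ at time $1+jR$. At least a fraction $(10d)^{-d}$ of these points lie in the same class modulo $10d\,\Z^d$, and for those the sets $[\De(c_k)]$ have mutual distances at least $2\La-2n\sqrt d>1$. Now \eqref{avoid} follows from Lemmas~\ref{L:seed} and~\ref{L:product}.

Consider oriented bond percolation on $\Z^d\times\N_0$, independent of $X$, with edges from $(k',j)$ to $(k,j+1)$ for $\|k'-k\|\leq1$, each closed independently with probability $\beta$. Let $q_j(O,\Theta)$ be the probability that no open path leads from $O\times\{0\}$ to $\Theta\times\{j\}$. Let $\Theta^\ast$ be the set of those $k'$ that have an open edge from $(k',j)$ to $\Theta\times\{j+1\}$. Then \eqref{avoid} gives $\P[O_{j+1}\cap\Theta=\emptyset]\leq\P[O_j\cap\Theta^\ast=\emptyset]$, while $\E[q_j(O,\Theta^\ast)]=q_{j+1}(O,\Theta)$. By induction on $j$,
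\[
\P^x[O_j\cap\Theta=\emptyset]\leq\E^x\big[q_j(O_0,\Theta)\big].
\]
Choose $k$ with $\|c_k-i\|\leq\La$ and take $\Theta=\{k\}$. If $k\in O_j$, then $X_{jR}$ meets $i+B_{3\La}$. If $|x\cap B_{r'}|\geq N'$, then by \eqref{hit}, with probability at least $1-(1-p)^{N'/(2|Q|)}$, the set $O_0$ meets a fixed finite set that does not depend on $x$. Finally, by Lemma~\ref{L:perc} in the appendix, if $\alpha$ is small enough, then $\limsup_jq_j(\{k'\},\{k\})\leq a$ for all $k'$ and $k$.
\end{proof}

\subsection{Steering}

We now assume $\theta>0$ again and use the notation of Section~\ref{S:offspring}. Let $\eta$ be the constant from Proposition~\ref{P:width}.

\begin{lemma}[Drift in every direction]\label{L:drift}
There is a $\gamma\in(0,1)$, depending only on $d,\la,\de$, with the following property. For all sufficiently small $\eps$ there are arbitrarily large $L$, a number $T_\ast\in s\N$ and a symmetric $L$-admissible time $\rho\leq T_\ast$ with values in $s\N$, such that $\P[\rho=T_\ast]\geq\eta/2$ and
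\[
\E\Big[\max_{h\in H_\rho}u\cdot h\,;\,H_\rho\neq\emptyset\Big]\geq\gamma L\qquad(u\in\R^d,\ \|u\|=1).
\]
\end{lemma}

\begin{proof}
Take a large $L$ as in Proposition~\ref{P:width} and write $\sigma:=\sigma_{\eta L}$. Let $\bar t$ be a median of the law of $\sigma$ given $\sigma<\tau_L$, and set
\[
\rho:=s\big(\lceil(\sigma\wedge\tau_L\wedge\bar t\,)/s\rceil+1\big),\qquad T_\ast:=s\big(\lceil\bar t/s\rceil+1\big).
\]
Then $\rho$ is symmetric and $L$-admissible, and $\P[\rho=T_\ast]\geq\P[\bar t\leq\sigma<\tau_L]\geq\eta/2$.

Also $\P[\sigma<\tau_L,\ \sigma\leq\bar t\,]\geq\eta/2$. On this event, choose $i,j\in S_\sigma$ at distance at least $\eta L$. Given the noise, both lie in $Z_\sigma$ with probability at least $1/4$. We condition on $\Fi_\sigma$ and on all of this having occurred. Then $\rho$ is known, and $\sigma+s\leq\rho\leq\sigma+2s$.

With probability $e^{-8d\la}$, no arrow starts or ends at $i$ or $j$ during $(\sigma,\sigma+1]$. Given this, the values $Z_{\sigma+1}(i)$ and $Z_{\sigma+1}(j)$ are independent of each other and of the rest of $Z_{\sigma+1}$. Each takes both values with probability at least $b:=\min\{e^{-\de},1-e^{-\de}\}$.

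Let $y_i:=M_{\sigma+1,\rho-1}\,e_i$. By \eqref{par2} and \eqref{speed}, for large $L$ the following has probability at least $\theta/4$: one has $|y_i|\geq2N$, and the process started in $e_i$ at time $\sigma+1$ stays within distance $\eta L/8$ of $i$ until time $\rho-1$. The analogous event for $j$ is independent of this one, since it depends on the noise in a disjoint ball. When both occur, $y_i$ and $y_j$ are disjoint, and changing $Z_{\sigma+1}(i)$ flips $Z_{\rho-1}$ precisely on $y_i$. So one of the two values of $Z_{\sigma+1}(i)$ gives $|Z_{\rho-1}\cap y_i|\geq N$, and likewise for $j$. If both inequalities hold, then by \eqref{hit} and \eqref{par1}, both sets meet a mixing cell at time $\rho$ with probability at least $1/2$. The centres of these cells have distance at least $3\eta L/4-2n\sqrt d\geq\eta L/2$. Altogether,
\[
\P\big[\diam\Sigma_\rho(Z_{\rho-1})\geq\eta L/2\big]\geq\frac{\eta}{8}\,e^{-8d\la}\Big(\frac{\theta b}{4}\Big)^2\,\frac12=:2c_0.
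\]
The constant $c_0$ does not depend on $\eps$. For $\eps\leq c_0$, Lemma~\ref{L:step} yields $\E[\diam H_\rho]\geq c_0\eta L/2$. By the invariance of the law of $H_\rho$ and by \eqref{sym},
\[
\E\Big[\max_{h\in H_\rho}u\cdot h\,;H_\rho\neq\emptyset\Big]=\frac12\,\E\Big[\max_{h,h'\in H_\rho}u\cdot(h-h')\,;H_\rho\neq\emptyset\Big]\geq\frac{\E[\diam H_\rho]}{2d}.
\]
So we can take $\gamma:=c_0\eta/(4d)$.
\end{proof}

\begin{proposition}[Survival implies the finite-size condition]\label{P:block}
If $\la,\de>0$ and $\theta(\la,\de)>0$, then $({\rm B}_\alpha)$ holds for every $\alpha\in(0,1)$.
\end{proposition}

\begin{proof}
Since $\eta$ and $\gamma$ do not depend on $\eps$, we can choose first an integer $m\geq3$ and then $\eps$, small enough for Lemma~\ref{L:drift}, such that
\begin{equation}\label{choice}
\omega\cdot(2m/\gamma+2)<\alpha,\qquad\text{where }\ \omega:=\frac2\eta\Big(\frac{16}{m^2}+\eps\Big).
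\end{equation}
This fixes $n$. Take a large $L$ and $\rho,T_\ast$ as in Lemma~\ref{L:drift}, and set $\La:=mL$ and $R:=(\lceil2m/\gamma\rceil+1)T_\ast$. Fix $c\in\R^d$ and $z_0\in\Ga$ with $\|z_0-c\|\leq2\La$, and consider the task $(\De(c),A(c),R)$.

We first note that if $\Ga\cap(z+B_{3L})\subset\De(c)$ and $\rho'$ is $L$-admissible with $t+\rho'\leq R$, then
\begin{equation}\label{stopping}
v_t(z)\leq\E\Big[\min_{h\in H_{\rho'}}v_{t+\rho'}(z+h)\Big].
\end{equation}
To see this, let $V_k:=M_{t,t+k}\F^{Q_z}$. Consider the process that equals $U_{t+k}(V_k)$ as long as the support of the evolving subspace has not left $[\De(c)]$, and equals $1$ afterwards. Because $U\leq U^{\rm wait}$, it is a submartingale. We stop it at $k=\rho'-1$, computed from the noise seen from $(z,t)$. On $\{\tau_{2L}>\rho'-1\}$ the support has stayed in $z+B_{2L}\subset[\De(c)]$, and we use $U\leq U^{\rm new}$. Off this event we use the bound $1$. This gives \eqref{stopping}.

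Let $c(t)$ move at constant velocity from $c(0)=z_0$ to $c(R-T_\ast)=c$ and stay there until time $R$. Its speed is at most $\gamma L/T_\ast$. We show by backward induction on $t\in\{0,s,2s,\ldots,R\}$ that
\begin{equation}\label{super}
v_t(z)\leq\frac{\|z-c(t)\|^2}{\La^2}+\omega\Big\lceil\frac{R-t}{T_\ast}\Big\rceil\qquad(z\in\De(c)).
\end{equation}
This is clear if $t=R$ or $\|z-c(t)\|\geq\La$. Otherwise $\|z-c\|\leq3\La$, so \eqref{stopping} applies to the symmetric $L$-admissible time $\rho':=\rho\wedge(R-t)$. Write $c(t)-z=\|c(t)-z\|\,u$ with $\|u\|=1$. Let $h$ maximise $u\cdot h$ over $H:=H_{\rho'}$, and let $b:=c(t+\rho')-c(t)$. Then $\|b\|\leq\gamma L$ and $\|h-b\|\leq4L$, so
\[
\|z+h-c(t+\rho')\|^2\leq\|z-c(t)\|^2-2\|z-c(t)\|\;u\cdot(h-b)+16L^2.
\]
We have $\E[u\cdot(h-b);H\neq\emptyset]\geq0$. For $t\leq R-T_\ast$ this follows from Lemma~\ref{L:drift}, since then $\rho'=\rho$. For $t>R-T_\ast$ it holds because $b=0$ and the law of $H$ is symmetric. Next, passing from $t$ to $t+\rho'$ never increases the ceiling in \eqref{super}, and lowers it by one if $\rho=T_\ast$. By \eqref{stopping}, Lemma~\ref{L:step} and the induction hypothesis,
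\[
v_t(z)\leq\eps+\frac{\|z-c(t)\|^2}{\La^2}+\frac{16}{m^2}+\omega\Big(\Big\lceil\frac{R-t}{T_\ast}\Big\rceil-\frac\eta2\Big),
\]
which is \eqref{super}. Taking $t=0$ and $z=z_0$, we get $v_0(z_0)<\alpha$ from \eqref{choice}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:local}]
Survival forces $\la>0$. If $\de=0$, the claim follows from the convergence to product measure recalled in Section~\ref{S:long}. Let $\de>0$. It suffices to prove the claim with $4a$ in place of $a$. Take $\alpha$ from Proposition~\ref{P:compare}, take $n,\La,R$ from Proposition~\ref{P:block}, and choose $N'$ with $(1-p)^{N'/(2|Q|)}\leq a$.

For each $x$ there are $t_1$ and $r'$ such that
\[
\P^x\big[X_{t_0}\neq\zero,\ |X_{t_0}\cap B_{r'}|<N'\big]\leq2a\qquad(t_1\leq t_0\leq t_1+R).
\]
For finite $x$, use \eqref{growth} to choose $t_1$, and then \eqref{speed} to choose $r'$. For infinite $x$ one can take $t_1=0$, since almost surely infinitely many sites of $x$ see neither a death nor an incoming arrow during $[0,R]$.

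Now write $t=t_0+jR$ with $t_0\in[t_1,t_1+R]$. The Markov property at time $t_0$ and Proposition~\ref{P:compare} give
\[
\limsup_{t\to\infty}\P^x\big[X_t\neq\zero,\ X_t\cap(i+B_{3\La})=\emptyset\big]\leq4a.
\]
As $\La$ depends on neither $x$ nor $i$, we can take $r:=\lceil3\La\rceil$.
\end{proof}

\section{The main convergence result}\label{S:main}

In this section we deduce Theorem~\ref{T:main} from Proposition~\ref{P:local}. For a cCP $X$, a configuration $x\in\Ti$ and a finite $y$, let
\[
\Phi(x,y):=\E^x\big[(-1)^{|X_1\cap y|}\big].
\]

\begin{lemma}[Parity indeterminacy]\label{L:parity}
Let $X$ and $Y$ be independent \emph{cCP}$(\la,\de)$s with $\la+\de>0$, started in $x\in\Ti$ and in a finite $y$. Then
\[
\lim_{t\to\infty}\E\big[|\Phi(X_t,Y_t)|\,;\,X_t\neq\zero,\ Y_t\neq\zero\big]=0.
\]
\end{lemma}

\begin{proof}
If $\theta(\la,\de)=0$, then $Y$ is a finite sum of processes that die out, and there is nothing to prove. So let $\theta(\la,\de)>0$. Fix $a>0$, take $r\geq1$ as in Proposition~\ref{P:local}, and let $C_1,\ldots,C_{2m}$ be translates of $\{-r,\ldots,r\}^d$ with mutual distances greater than $1$.

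Suppose that at least $m$ of these cubes meet both $x'\in\Ti$ and a finite $y'$, and consider the process $X'$ started in $x'$. Call a cube isolated if no arrow during $(0,1]$ has exactly one endpoint in it. The cubes are isolated independently, with a probability $p'>0$. Condition on all arrows and deaths except those inside the isolated cubes. Then $(-1)^{|X'_1\cap y'|}$ is a fixed sign times the product of the independent signs $(-1)^{|X'_1\cap y'\cap C_l|}$ of the isolated cubes. If $C_l$ is isolated and meets $x'$, then by Lemma~\ref{L:control}, $X'_1\cap C_l$ takes every nonzero value with positive probability. If $C_l$ also meets $y'$, its sign therefore takes both values. There are only finitely many local configurations, so the mean of this sign has absolute value at most $1-c$, where $c>0$ depends only on $r,d,\la,\de$. Hence $|\Phi(x',y')|\leq(1-cp')^m$.

By Proposition~\ref{P:local} and Markov's inequality, the probability that $X_t$ and $Y_t$ are nonzero while more than $m$ cubes are missed by at least one of them has limit superior at most $4a$. So the limit superior of the expectation in the lemma is at most $4a+(1-cp')^m$. Let first $m\to\infty$ and then $a\to0$.
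\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By dominated convergence we may assume that $X_0$ is deterministic. Let $Y$ be an independent 2CP with the same parameters, started in $y=(y_1,y_2)\in\Ui_{\rm fin}$, and put $J:=I(X)\cap I(Y)$. By \eqref{nuI}, the integral of $\psib(\,\cdot\,,y)$ with respect to the claimed limit is $\P[J=\emptyset]$. By \eqref{dual}, $\E[\psib(X_{2t+1},y)]=\E[\psib(X_{t+1},Y_t)]$. It therefore suffices to show that
\begin{equation}\label{goal}
\lim_{t\to\infty}\E\big[\psib(X_{t+1},Y_t)\big]=\P[J=\emptyset].
\end{equation}
We split the expectation into three parts.

On $\{J=\emptyset\}$ one has $\psib(X_{t+1},Y_t)=1$ for all large $t$. This part converges to $\P[J=\emptyset]$.

Next consider $\{1\in J\}$. By \eqref{dual}, applied to $(y_1,\zero)$, and by \eqref{CPcc},
\[
\P\big[X^1_{t+1}\cap Y^1_t\neq\emptyset\big]=\P\big[X^1_{2t+1}\cap y_1\neq\emptyset\big]\longrightarrow\P[1\in I(X)]\,\P[1\in I(Y)]=\P[1\in J].
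\]
The event on the left is contained in $\{X^1_{t+1}\neq\zero,\ Y^1_t\neq\zero\}$, which decreases to $\{1\in J\}$. Hence $\P[1\in J,\ X^1_{t+1}\cap Y^1_t=\emptyset]\to0$. Since $\psib$ vanishes when the first components intersect, this part tends to zero.

Finally, the indicator of $\{J=\{2\}\}$ is the almost sure limit of the indicators of
\[
E_t:=\{X^1_t=\zero\text{ or }Y^1_t=\zero\}\cap\{X^2_t\neq\zero,\ Y^2_t\neq\zero\}.
\]
On $E_t$ one has $\psib(X_{t+1},Y_t)=(-1)^{|X^2_{t+1}\cap Y^2_t|}$. By the Markov property at time $t$,
\[
\E\big[\psib(X_{t+1},Y_t);E_t\big]=\E\big[\Phi(X^2_t,Y^2_t);E_t\big],
\]
where $\Phi$ is defined with the rates of the second component. This tends to zero by Lemma~\ref{L:parity}, and \eqref{goal} follows. The statement about invariant laws is obtained by starting $X$ in such a law.
\end{proof}

\section{Survival}\label{S:surv}

In this section we prove Theorem~\ref{T:crit}. As in \cite{BG90}, the point is that a finite-size condition is stable under small changes of the parameters.

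\begin{lemma}[The finite-size condition is open]\label{L:open}
If $({\rm B}_\alpha)$ holds at $(\la,\de)\in(0,\infty)^2$, then it holds with the same $n,\La,R$ in a neighbourhood of $(\la,\de)$.
\end{lemma}

\begin{proof}
The law of $m_{z,t}$ is a transition probability of a finite Markov chain, so it is continuous in $(\la,\de)$. Hence so are the probability of a flag, the number $p$, and the law of $\Sigma_t\cap\De$ for finite $\De$. For a fixed task, the subspace $M_{t,t'}V$, killed when it leaves $\F^{[\De]}$, is a finite Markov chain as well. By backward induction, all quantities in \eqref{DP} are continuous in $(\la,\de)$. Up to translations by $\Ga$, only finitely many triples $(\De(c),A(c),z)$ occur in $({\rm B}_\alpha)$. So the condition consists of finitely many strict inequalities between continuous functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:crit}]
The cCP started in $e_0$ is a non-explosive Markov chain on a countable set. Its transition probabilities at a fixed time are sums, over finite paths, of continuous non-negative functions of $(\la,\de)$. They are thus lower semicontinuous, and as they add up to one, the law of $X_t$ is continuous in total variation. Therefore $\theta=\inf_t\P^{e_0}[X_t\neq\zero]$ is upper semicontinuous, and it is continuous at each point where it vanishes.

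Let $\theta(\la,\de)>0$ and $a\in(0,1/2)$. Take $\alpha$ from Proposition~\ref{P:compare}. By Proposition~\ref{P:block}, $({\rm B}_\alpha)$ holds at $(\la,\de)$. Choose $N'$ with $(1-p)^{N'/(2|Q|)}<a$. By Lemma~\ref{L:open} and the continuity of $p$, both statements remain true for all $(\la',\de')$ near $(\la,\de)$. For these parameters, Proposition~\ref{P:compare} shows that each configuration with at least $N'$ ones survives with probability at least $1-2a$. By the Markov property, for each $t$,
\[
\liminf_{(\la',\de')\to(\la,\de)}\theta(\la',\de')\geq(1-2a)\,\P^{e_0}\big[|X_t|\geq N'\big],
\]
where $X$ is a cCP$(\la,\de)$. Letting $t\to\infty$, using \eqref{growth}, and then letting $a\to0$ proves lower semicontinuity.

It follows that $\{\la>0:\theta(\la,1)=0\}$ is closed in $(0,\infty)$. This set contains $(0,\la^-_{\rm cCP})$ and has supremum $\la^+_{\rm cCP}$, so it contains both critical values.
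\end{proof}

\appendix

\section{A contour estimate}\label{S:app}

Here we prove the bound on oriented percolation that was used for Proposition~\ref{P:compare}, in the notation of that proof. The argument is the usual contour count; compare \cite{Dur84}.

\begin{lemma}[Point-to-point connections]\label{L:perc}
For all $k',k\in\Z^d$,
\[
\limsup_{j\to\infty}q_j(\{k'\},\{k\})\leq\beta+\sum_{\ell\geq1}5\ell\,3^\ell\beta^{\ell/3}.
\]
The right-hand side tends to zero as $\beta\to0$.
\end{lemma}

\begin{proof}
Choose a self-avoiding nearest-neighbour path $(\pi_l)_{l\in\Z}$ in $\Z^d$ with $\pi_0=k'$ and $\pi_m=k$ for some $m\geq0$. The map $(a,b)\mapsto(\pi_{a-b},a+b)$ embeds $\N_0^2$, with edges oriented to the east and north, in our graph. At the cost of the term $\beta$, we can use one edge from $(k,j-1)$ to $(k,j)$ to adjust the parity of $j$. It thus suffices to bound the probability that there is no open path from $(0,0)$ to $(a,b)$ in the rectangle $[0,a]\times[0,b]$, where $a=b+m$ and $b\geq3m+1$.

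If there is no such path, the set of points reachable from $(0,0)$ is separated from $(a,b)$ by a self-avoiding path in the planar dual. This path runs from the left or top side of the rectangle to the bottom or right side, and has the reachable set on its right. Each of its steps to the south or east crosses a closed edge. Let $\ell$ be its length.

If the path runs from left to bottom or from top to right, then at least half of its steps go south or east, and in each case it has at most $\ell$ possible starting points. In the two remaining cases $\ell\geq b$, so there are at most $a+b\leq3\ell$ starting points. In these cases the steps to the north or west outnumber the others by at most $m\leq\ell/3$. Hence there are at most $5\ell\,3^\ell$ possible paths of length $\ell$, and each of them requires at least $\ell/3$ specified edges to be closed.
\end{proof}

\end{document}
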